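# The sine-Gordon field on the plane for all β² < 8π: convergence and a mass gap at every positive coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the massive sine-Gordon measure on $\mathbb R^2$ in the whole subcritical range $\beta^2<8\pi$. For every positive coupling, the ultraviolet and volume cutoffs can be removed jointly, without subsequences. The limit is non-Gaussian, satisfies the Osterwalder–Schrader axioms and has a mass gap. We also prove infinite-volume tightness for every real coupling, and construct a non-Gaussian massless field modulo constants in the same range.

## 1. Introduction

### The model

Fix $\beta>0$ with $\beta^2<8\pi$, and put
$$b=\beta^2/4\pi,\qquad \sigma=2-b>0 .$$
Let $z\in\mathbb R$, $0<m\le1$, $L\ge1$ and $\mathbb T=(\mathbb R/L\mathbb Z)^2$. We use two kinds of ultraviolet cutoff $\varepsilon$.

* **Mollifier.** The field $\phi$ is centred Gaussian on $\mathbb T$ with covariance $(m^2-\Delta)^{-1}$, and $\psi=\beta\varrho_\varepsilon*\phi$. Here $\varrho_\varepsilon=\varepsilon^{-2}\varrho(\cdot/\varepsilon)$, where $\varrho\in C_c^\infty(B(0,1))$ is even and has integral one.
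* **Lattice.** Here $L/\varepsilon\in\mathbb N$, the field $\phi$ lives on $\varepsilon\mathbb Z^2/L\mathbb Z^2$, the Laplacian is the nearest-neighbour one, and $\psi=\beta\phi$. Integrals mean $\varepsilon^2\sum_x$, and $\nabla$ means difference quotients.

Write $\mathbb P,\mathbb E$ for the Gaussian law and expectation, and define
$$d\mu_{\varepsilon,L}\propto\exp\Big(z_\varepsilon\int_{\mathbb T}\cos\psi\Big)d\mathbb P,\qquad z_\varepsilon=z\exp\big(\tfrac12\mathbb E_{m=1}\psi(0)^2\big).$$
Expectation under this measure is $\langle\cdot\rangle$. We view $\phi$ as a periodic element of $\mathcal S'(\mathbb R^2)$. By scaling, $m=1$ is already the general massive case. We allow $m<1$ in order to let $m\to0$ at the end.

### Previous results

Gubinelli, Hairer, Oh and Zine [1] consider the mollified model with $m=1$, $|z|=1/\beta$ and $\beta^2<4\pi$. They obtain subsequential limits as $\varepsilon\to0$ and then $L\to\infty$. The strongest other results known to me are the following.

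* **Finite volume.** Pelaič [2] and Bonnefont, Rajamäki and Vargas [3] construct the measure for all $\beta^2<8\pi$ and all real $z$, following earlier work [4, 5]. Meyer [6] gives order-by-order estimates in this range and a construction for $\beta^2<48\pi/7$.
* **Infinite volume, small coupling.** Gubinelli and Meyer [7] work on the plane for $\beta^2<6\pi$. For small $|z|$ they prove the Osterwalder–Schrader axioms, decay of correlations and non-Gaussianity. Radu [8] proves a log-Sobolev inequality for $\beta^2<8\pi$, which is uniform in the volume for small $|z|$.
* **Infinite volume, any positive coupling.** Correlation inequalities give a monotone limit as the interaction region grows. This method is due to Fröhlich and Park [9]. Bauerschmidt and Webb [10] use it for $\beta^2<6\pi$, including the massless field modulo constants. At $\beta^2=4\pi$ they identify the massless model with free fermions.

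A recent preprint of Bhattacharya [11] treats a different model, the massless one at $\beta^2=8\pi$ with a running stiffness.

### Results

**Theorem 1.** *Let $\beta^2<8\pi$ and $z\in\mathbb R$. As $\varepsilon\to0$, $\mu_{\varepsilon,L}$ converges weakly to a measure $\mu_L$ that does not depend on the choice of cutoff. For every $\alpha>0$, the family $(\mu_L)_{L\ge1}$ is tight in $\mathcal C^{-\alpha}(\mathbb R^2)$ with weight $(1+|x|)^{-\alpha}$.*

**Theorem 2 (main theorem).** *Let $\beta^2<8\pi$ and let $z>0$ be arbitrary.*

1. *As $\varepsilon\to0$ and $L\to\infty$, at any relative speed, $\mu_{\varepsilon,L}$ converges weakly in $\mathcal S'(\mathbb R^2)$ to a measure $\mu$ that does not depend on the choice of cutoff. In particular $\mu_L\to\mu$.*
2. *The measure $\mu$ is Euclidean invariant and reflection positive, and $\int e^{\phi(f)}d\mu\le e^{\frac12(f,(m^2-\Delta)^{-1}f)}$ for real $f\in\mathcal S$.*
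3. *There is $m_*>0$ with the following property. If $F,F'\in L^2(\mu)$ depend on the field in two open half-planes at distance $t$, then*
$$|\operatorname{Cov}_\mu(F,F')|\le e^{-m_*t}\sqrt{\operatorname{Var}_\mu F\,\operatorname{Var}_\mu F'} .$$
4. *The measure $\mu$ is not Gaussian.*

Thus $\mu$ satisfies the Osterwalder–Schrader axioms in the form of [12, §6.1]. Its Hamiltonian has a unique vacuum and no spectrum in $(0,m_*)$.

**Theorem 3.** *Let $\beta^2<8\pi$ and $z>0$. As $m\downarrow0$, the law under $\mu$ of $\phi$ modulo constants converges. The limit is Euclidean invariant, reflection positive and not Gaussian.*

Existence of a finite-volume ultraviolet limit is known [2, 3]. To my knowledge, the following are new:

* the infinite-volume limits for $6\pi\le\beta^2<8\pi$, and tightness in that range at arbitrary real coupling;
* full convergence of the periodic measures, the mass gap and non-Gaussianity for all $z>0$, even in the range $\beta^2<4\pi$ of [1].

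For $z<0$ a phase transition is expected, and in infinite volume we claim only tightness. We do not claim a gap at $m=0$.

### Method

Section 3 gives an ultraviolet approximation whose error is small per unit volume. It uses the Polchinski equation, a martingale as in [13], and charge-conjugation cancellations as in [3, 6]. A local large-field cutoff and Ginibre's inequality make it uniform in the volume. Section 4 deduces convergence of the measures from convergence of a pressure.

Section 5 proves the gap. We show that a large sign cluster of $\phi$ carries an amount of field proportional to its size. A covering lemma for curves then shows that the Gaussian upper bound makes such clusters exponentially rare. This last step is related to the tortuosity arguments of [14, 15, 16].

Except in the proof of Theorem 1, we take $z\ge0$.

## 2. Correlation inequalities

Consider a centred Gaussian family, and let $Y,Y_a,Z$ denote real linear functionals of it. Call $U$ *positive* if $U=\text{const}+\int\cos Y_a\,\nu(da)$ for a finite measure $\nu\ge0$. Let $\langle\cdot\rangle_U$ be the Gaussian expectation reweighted by $e^U$. The next lemma is classical [17, 9].

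**Lemma 2.1.** *If $U$ and $U'$ are positive, then*
$$\langle\cos Y\rangle_{U+U'}\ge\langle\cos Y\rangle_U\ge e^{-\mathbb EY^2/2},\qquad\langle e^Y\rangle_U\le e^{\mathbb EY^2/2}.\tag{2.1}$$

*Proof.* Take an independent copy of the family, marked by a tilde. The families $Y^\pm=(Y\pm\tilde Y)/2$ are independent and identically distributed, and
$$\cos Y+\cos\tilde Y=2\cos Y^+\cos Y^-,\qquad\cos Y-\cos\tilde Y=-2\sin Y^+\sin Y^-,$$
$$\cosh Y-\cosh\tilde Y=2\sinh Y^+\sinh Y^- .$$
Expanding $e^{U+\tilde U}$ writes $\operatorname{Cov}_U(\cos Y,\cos Z)$ and $-\operatorname{Cov}_U(\cosh Y,\cos Z)$ as sums of integrals of squares. Now interpolate linearly between potentials, and use that the measures are even. ∎

We have $-t^2/2=\lim_{a\to0}a^{-2}(\cos at-1)$ and $-|t|=\frac2\pi\int_0^\infty a^{-2}(\cos at-1)\,da$. Hence reweighting by $e^{-cZ^2}$ or $e^{-c|Z|}$, with $c\ge0$, can only increase $\langle\cos Y\rangle_U$. Letting $c\to\infty$, the same holds for conditioning on $Z=0$.

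A nonnegative quadratic form can be written $\mathsf q=\sum a_i\xi_i^2$ with independent standard Gaussians $\xi_i$. Call $\max a_i$ its norm. Since $e^{\mathsf q}$ is a mixture of exponentials $e^Y$,
$$\langle e^{\mathsf q}\rangle_U\le\mathbb Ee^{\mathsf q}\le e^{2\mathbb E\mathsf q}\qquad\text{if }\mathsf q\text{ has norm at most }1/4.\tag{2.2}$$

The lattice model is ferromagnetic, so increasing functions are positively correlated (the FKG inequality [18]). Write $F\prec h$ if both $\phi(h)+F$ and $\phi(h)-F$ are increasing.

**Lemma 2.2.** *On the lattice, if $F\prec h$ and $F'\prec h'$, then*
$$|\operatorname{Cov}(F,F')|\le\langle\phi(h)\phi(h')\rangle,\qquad\log\langle e^{F-\langle F\rangle}\rangle\le5m^{-2}\|h\|_2^2 .$$

*Proof.* The first bound is Newman's [19]. It follows by adding the FKG inequalities for the pairs $(\phi(h)+F,\phi(h')\pm F')$ and $(\phi(h)-F,\phi(h')\mp F')$.

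For the second, let $F_\pm=\phi(h)\pm(F-\langle F\rangle)$. These are increasing and centred, so Jensen's inequality and FKG give
$$\langle e^{2F_+}\rangle\le\langle e^{2F_+}\rangle\langle e^{2F_-}\rangle\le\langle e^{4\phi(h)}\rangle .$$
Apply Cauchy–Schwarz to $e^{F_+}e^{-\phi(h)}$ and use (2.1). ∎

Put $f_x=f(\cdot-x)$ and
$$\mathcal U_f(\phi)=\int_{\mathbb T}\cos\phi(f_x)\,dx,\qquad P_{\varepsilon,L}(\tau)=L^{-2}\log\langle e^{\tau\mathcal U_f}\rangle .$$
The function $P_{\varepsilon,L}$ is convex, and $P'_{\varepsilon,L}(0)=\langle\cos\phi(f)\rangle=\langle e^{i\phi(f)}\rangle$. On the lattice, Lemma 2.2 gives
$$0\le P_{\varepsilon,L}(\tau)-\tau P'_{\varepsilon,L}(0)\le5m^{-2}\|f\|_1^2\tau^2.\tag{2.3}$$

**Lemma 2.3.** *On any probability space, suppose $|F|\le aL^2$ and $\log\langle e^{q|H|}\rangle\le aL^2$ for some $q\ge1$. Then*
$$|\log\langle e^{F+H}\rangle-\log\langle e^F\rangle|\le3aL^2/q .$$

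*Proof.* After reweighting by $e^F$, the expectation of $e^{q|H|}$ is at most $e^{3aL^2}$. Apply Jensen's inequality. ∎

We will use the following special case under $\langle\cdot\rangle_U$. Suppose $|H|\le C\int_{\mathbb T}\mathsf q_x^{1/2}dx$, where $\int\mathsf q_xdx$ has norm at most $\eta^2$ and Gaussian mean at most $\eta^2L^2$. Since $\eta^{-1}\mathsf q_x^{1/2}\le1+\mathsf q_x/(4\eta^2)$, (2.2) gives, for small $\eta$,
$$|\log\langle e^{F+H}\rangle_U-\log\langle e^F\rangle_U|=O(\eta L^2).\tag{2.4}$$

## 3. An ultraviolet estimate uniform in the volume

Constants in this section do not depend on $\varepsilon$, $L$, $m$ or the scales.

### 3.1 Scale decomposition

We use the finite-range construction of [20]. Choose an even Schwartz function $\vartheta\ge0$ with Fourier support in $[-1,1]$ and $\int_0^\infty t\vartheta(t)dt=1$. Let $\lambda(p)\asymp m^2+|p|^2$ be the symbol of $m^2-\Delta$. For the mollifier and the lattice respectively, put
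$$c_t=t\,\vartheta(t\sqrt\lambda),\qquad c_t=t\sum_{n\in\mathbb Z}\vartheta\big(2t(\theta-2\pi n)/\varepsilon\big),$$
where $\theta\in(0,\pi)$ is defined by $\lambda=16\varepsilon^{-2}\sin^2(\theta/2)$.

In both cases $\int_0^\infty c_t\,dt=1/\lambda$. In the first case the kernel of $c_t$ has range at most $t$, by finite propagation speed. In the second, Poisson summation shows that $c_t$ is a polynomial in $\lambda$ of degree at most $2t/\varepsilon$, so its range is at most $2t$.

Let $(\phi_\ell)_{\ell\ge\varepsilon}$ be the Gaussian process with independent increments and covariance $\int_{\ell-\varepsilon}^\infty c_t\,dt$, so that $\phi_\varepsilon=\phi$. Define $\psi_\ell$ from $\phi_\ell$ as $\psi$ is defined from $\phi$. The covariance of $\psi_s-\psi_\ell$ is
$$G_{s,\ell}=\int_s^\ell\Gamma_r\frac{dr}r,\qquad\hat\Gamma_\ell=\beta^2\ell\,c_{\ell-\varepsilon},$$
with an extra factor $\hat\varrho(\varepsilon p)^2$ for the mollifier. Treating $\ell\le2\varepsilon$ and $\ell\ge2\varepsilon$ separately, we get, for every $q$,
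$$0\le\hat\Gamma_\ell\le C_q\ell^2(1+\ell\sqrt\lambda)^{-q},\qquad\hat G_{\ell,\infty}\le C_q\lambda^{-1}(1+\ell\sqrt\lambda)^{-q}.\tag{3.1}$$

The kernel $\Gamma_\ell$ has range at most $2\ell$. For $\varepsilon\le s\le\ell\le1$,
$$|\nabla_x^i\nabla_y^j\Gamma_\ell(x,y)|\le C_{ij}\ell^{-i-j},\qquad G_{s,\ell}(x,x)=2b\log(\ell/s)+O(1).\tag{3.2}$$
For the second estimate, the regions $|p|\le1/\ell$ and $|p|\ge1/s$ contribute $O(1)$ by (3.1). Between them, $\hat G_{s,\ell}=\beta^2|p|^{-2}+O(s^2+\ell^{-2}|p|^{-4})$. It follows that
$$z_\ell:=z_\varepsilon e^{-G_{\varepsilon,\ell}(x,x)/2}\asymp z\ell^{-b}=z\ell^{\sigma-2}.\tag{3.3}$$
Finally, $\int_0^\ell c_t\,dt\le C\ell^2$ and $(1-\hat\varrho(\varepsilon p))^2/\lambda\le C\varepsilon^2$. Hence
$$\text{the covariance operator of }\phi-\psi_\ell/\beta\text{ is at most }C\ell^2.\tag{3.4}$$

In the rest of this section, scales are at most a small constant $\delta_0$, so that all balls used embed in $\mathbb T$.

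### 3.2 Perturbation theory to any fixed order

We allow the interaction to be restricted to a set $\Lambda$. Either $\Lambda=\mathbb T$ and we put $\mathcal V=L^2$, or $\Lambda$ lies in a unit square and we put $\mathcal V=1$.

For finitely supported signed measures $g,h$, let $Q(g)$ be the total mass, $g(\psi)=\int\psi\,dg$ and $\Gamma(g,h)=\iint\Gamma\,dg\,dh$. If $Q(d)=0$, put $|d|=\sup\{d(u):\operatorname{Lip}u\le1\}$.

A *test functional* is a measurable function $T(g)$, smooth on finite-dimensional subspaces, with
$$T(-g)=T(g),\qquad T(0)=0 .$$
Let $R_n=10^n$ and
$$\|T\|_{n,\ell,x}=\sup|\partial_{d_1}\cdots\partial_{d_j}T(g)| .$$
The supremum is over $0\le j\le2n$ and over measures supported in $B(x,R_n\ell)$ such that $g$ has total variation at most $n$, $Q(g)\in\mathbb Z$, $Q(d_i)=0$ and $|d_i|\le\ell$. The main example is $T_\psi(g)=\cos g(\psi)-1$, for which
$$\|T_\psi\|_{n,\ell,x}\le2\big(1+\ell\operatorname{Lip}(\psi;B(x,R_n\ell))\big)^{2n}.\tag{3.5}$$

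Define finite signed measures $w^n_{\ell,x}(dg)$ by $w^1_{\ell,x}(T)=1_\Lambda(x)z_\ell T(\delta_x)$ and, for $n\ge2$,
$$w^n_{\ell,x}(T)=\sum_{i+j=n}\int_\varepsilon^\ell B^{ij}_{s,x}(E_{s,\ell}T)\frac{ds}s,\qquad(E_{s,\ell}T)(g)=e^{-G_{s,\ell}(g,g)/2}T(g),\tag{3.6}$$
where
$$B^{ij}_{s,x}(T)=\frac14\int dy\iint w^i_{s,x}(dg)\,w^j_{s,y}(dh)\,\Gamma_s(g,h)\,[T(g-h)-T(g+h)] .$$
By induction, $w^n_{\ell,x}$ is supported on sums of $n$ signed unit charges in $B(x,R_n\ell)$. Indeed, only $|y-x|\le(R_i+R_j+2)s$ contributes, and $R_i+2R_j+2\le R_n$.

**Lemma 3.1.** *For every test functional $T$ and every $n$,*
$$|w^n_{\ell,x}(T)|+\sum_{i+j=n}|B^{ij}_{\ell,x}(T)|\le C_n\ell^{n\sigma-2}\|T\|_{n,\ell,x}.$$

*Proof.* For $n=1$ this is (3.3). Assume it for orders below $n=i+j$.

The function $H(g,h)=\Gamma_s(g,h)[T(g-h)-T(g+h)]$ is even in each variable separately, and vanishes if $g=0$ or $h=0$. By (3.2), its mixed derivatives of orders at most $2i$ in $g$ and $2j$ in $h$, at admissible points and in admissible directions, are bounded by $C\|T\|_{n,s,x}$. Apply the induction hypothesis in $h$, to $H$ and its $g$-derivatives, and then in $g$. The $y$-integral contributes $Cs^2$. This proves the bound on $B^{ij}$.

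Next we claim that
$$\|E_{s,\ell}T\|_{n,s,x}\le C(s/\ell)^b\|T\|_{n,\ell,x}.\tag{3.7}$$
Let $g$ be admissible at scale $s$, and write $g=Q\delta_x+d$ with $|d|\le Cs$. For neutral $d,d'$, (3.2) gives
$$|G_{s,\ell}(\delta_x,d)|\le C|d|/s,\qquad|G_{s,\ell}(d,d')|\le C|d||d'|/s^2 .$$
So $e^{-G_{s,\ell}(g,g)/2}$ and its admissible derivatives are $O((s/\ell)^{bQ^2})$. This proves the claim at points with $Q\ne0$.

If $Q=0$, use that $T$ and its first derivative vanish at $0$, because $T$ is even. Taylor's formula on the segment from $0$ to $g$ bounds $T(g)$ and its first derivatives at scale $s$ by $C(s/\ell)^2\|T\|_{n,\ell,x}$. Higher derivatives satisfy this bound directly, since each direction gains a factor $s/\ell$. As $b<2$, (3.7) follows.

Finally, (3.6) gives
$$|w^n_{\ell,x}(T)|\le C\ell^{-b}\int_0^\ell s^{(n-1)\sigma}\frac{ds}s\,\|T\|_{n,\ell,x}\le C\ell^{n\sigma-2}\|T\|_{n,\ell,x}.\qquad∎$$

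Fix $J\ge1$ and an integer $k$ with $k\sigma\ge J+2$. Put $v_{\ell,x}(\psi)=\sum_{n\le k}w^n_{\ell,x}(T_\psi)$. Its defect in the Polchinski equation is
$$r_{\ell,x}=-\ell\partial_\ell v_{\ell,x}+\tfrac12\mathbb E_uD^2v_{\ell,x}[u,u]+\tfrac12\int\mathbb E_u\,Dv_{\ell,x}[u]\,Dv_{\ell,y}[u]\,dy,\tag{3.8}$$
where $u$ is Gaussian with covariance $\Gamma_\ell$. Since $T_\psi(g-h)-T_\psi(g+h)=2\sin g(\psi)\sin h(\psi)$, the last term equals $\sum_{i,j\le k}B^{ij}_{\ell,x}(T_\psi)$. Differentiating (3.6) gives
$$r_{\ell,x}=e_{\ell,x}+\sum_{\substack{i,j\le k\\ i+j>k}}B^{ij}_{\ell,x}(T_\psi),\qquad e_{\ell,x}=-\frac12\sum_{n\le k}\int\Gamma_\ell(g,g)\,w^n_{\ell,x}(dg).\tag{3.9}$$
The number $e_{\ell,x}$ does not depend on the field, and it is $O(\ell^{\sigma-2})$ by Lemma 3.1.

### 3.3 The effective model

Let $\kappa=\sigma/(8k)$. Choose a smooth radial function $0\le\zeta\le1$, equal to $1$ on $B(0,10R_k)$ and supported in $B(0,20R_k)$. Set
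$$N_x(\psi)=\sum_{j=1}^3\ell^{2j-2}\int\zeta\Big(\frac{y-x}\ell\Big)|\nabla^j\psi(y)|^2dy .$$
Let $N_x^*$ be the same expression with $\zeta$ replaced by the indicator of $B(0,100R_{2k})$. By the continuous or discrete Sobolev inequality, $(\ell\operatorname{Lip}\psi)^2$ is at most $CN_x$ on $B(x,R_k\ell)$, and at most $CN_x^*$ on $B(x,R_{2k}\ell)$.

Choose a smooth $0\le\chi\le1$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
$$\tilde v_{\ell,x}=\chi(\ell^{2\kappa}N_x)\,v_{\ell,x},\qquad W_\ell=\int_\Lambda\tilde v_{\ell,x}\,dx .$$
Apply Lemma 3.1 to $T_\psi$ and to its field derivatives $-g(u)\sin g(\psi)$ and $-g(u)^2\cos g(\psi)$, which are also test functionals. Since $2k\kappa\le\sigma/2$, we obtain for all fields
$$|D^j\tilde v_{\ell,x}[u,\dots,u]|\le C\ell^{\sigma/2-2}\big(|u(x)|+N_x(u)^{1/2}\big)^j,\qquad j=0,1,2.\tag{3.10}$$

Extend $\langle\cdot\rangle$ to the whole process $(\phi_\ell)$ by reweighting its Gaussian law with $\exp(z_\varepsilon\int_\Lambda\cos\psi)$. Lemma 2.1 applies to this joint law.

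**Proposition 3.2.** *For $\varepsilon\le\delta\le\delta_0$ there is a random variable $\mathcal R$ such that, for every bounded $F=F(\psi_\delta)$,*
$$\langle F\rangle^\delta:=\frac{\mathbb E[Fe^{W_\delta(\psi_\delta)}]}{\mathbb E[e^{W_\delta(\psi_\delta)}]}=\frac{\langle Fe^{\mathcal R}\rangle}{\langle e^{\mathcal R}\rangle},$$
*and*
$$\log\langle e^{q|\mathcal R|}\rangle\le Cq\delta^J\mathcal V\qquad\text{for }1\le q\le c\delta^{-\sigma/2}.$$
*In particular, $|\langle F\rangle-\langle F\rangle^\delta|\le C_{\mathcal V}\delta^J\|F\|_\infty$.*

*Proof.* Let $\tilde r_{\ell,x}$ be the defect (3.8) of $\tilde v$. Only $|y-x|\le50R_k\ell$ contributes to it.

Suppose $N_x^*\le\ell^{-2\kappa}$. Then all cutoff factors involved are locally constant and equal to one, so $\tilde r_{\ell,x}=r_{\ell,x}$. By (3.9), (3.5) and Lemma 3.1,
$$|\tilde r_{\ell,x}-e_{\ell,x}|\le C\ell^{(k+1)\sigma-2-4k\kappa}\le C\ell^J .$$

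For general fields, use (3.10), the bound $\mathbb E_u(u(x)^2+N_x(u))\le C$, and $|\ell\partial_\ell N_x|\le CN_x^*$. Also, on the support of the cutoff, $|\ell\partial_\ell v_{\ell,x}|\le C\ell^{\sigma/2-2}$ by (3.6) and Lemma 3.1. Altogether,
$$\int|\tilde r_{\ell,x}(\psi_\ell)-e_{\ell,x}|\,dx\le C\ell^J\mathcal V+C\ell^{\sigma/2}X_\ell,\tag{3.11}$$
where
$$X_\ell=\ell^{-2}\int_\Lambda N_x^*(\psi_\ell)\,1\{N_x^*(\psi_\ell)>\ell^{-2\kappa}\}\,dx .$$

*Large fields.* Cover $\Lambda$ by at most $C\mathcal V\ell^{-2}$ disjoint squares $B$ of side comparable to $\ell$. Let $N_B$ be the form defining $N^*$, integrated over the $100R_{2k}\ell$-neighbourhood of $B$ and evaluated at $\psi_\ell$. Then
$$X_\ell\le C\sum_B\big(N_B-\tfrac12\ell^{-2\kappa}\big)_+ .$$
By (3.1) and bounded overlap, for any set $S$ of squares the form $\sum_{B\in S}N_B$ has norm at most $C$ and Gaussian mean at most $C\#S$. We use $e^{t_+}\le1+e^t$, expand the product over squares, and apply (2.2). For a small $c>0$ this gives
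$$\langle e^{cX_\ell}\rangle\le\big(1+Ce^{-c'\ell^{-2\kappa}}\big)^{C\mathcal V\ell^{-2}}\le e^{C\ell^J\mathcal V}.\tag{3.12}$$

*The identity.* Let $\ell$ decrease from $\delta$ to $\varepsilon$. By Itô's formula, applied in $H^3(\mathbb T)$ for the mollifier,
$$\exp\Big(W_\ell(\psi_\ell)-\int_\ell^\delta\!\!\int\tilde r_{s,x}(\psi_s)\,dx\frac{ds}s\Big)$$
is $e^{W_\delta(\psi_\delta)}$ times the stochastic exponential of a martingale. For fixed $\varepsilon$ and $L$, that martingale has bounded quadratic variation by (3.10). The displayed process is therefore a true martingale. This proves the identity with
$$\mathcal R=W_\varepsilon(\psi)-z_\varepsilon\int_\Lambda(\cos\psi-1)-\int_\varepsilon^\delta\!\!\int(\tilde r_{s,x}(\psi_s)-e_{s,x})\,dx\frac{ds}s,$$
because deterministic constants cancel in the ratio.

Since $v_{\varepsilon,x}=1_\Lambda(x)z_\varepsilon(\cos\psi(x)-1)$, (3.11) gives
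$$|\mathcal R|\le C\delta^J\mathcal V+C\varepsilon^{\sigma/2}X_\varepsilon+C\int_\varepsilon^\delta s^{\sigma/2}X_s\frac{ds}s .$$
The coefficients of the variables $X_s$ have total mass $O(\delta^{\sigma/2})$. Jensen's inequality and (3.12) now give the exponential bound. ∎

The next corollary says that the field is close to the free field at short distances, whatever the size of $z$.

**Corollary 3.3.** *Let $\Lambda=\mathbb T$ and $\|f\|_*=\sup_p|\hat f(p)|\lambda(p)^{-1/2}$. For $\varepsilon\le\delta\le\delta_0$,*
$$|\langle\cos\phi(f)\rangle-\mathbb E\cos\phi(f)|\le C\delta\|f\|_2+C\delta^{\sigma/4-1}\|f\|_* .$$

*Proof.* By (3.4) and (2.1), replacing $\phi$ by $\psi_\delta/\beta$ costs at most $C\delta\|f\|_2$ in either expectation.

Let $F=\mathcal U_f(\psi_\delta/\beta)-\mathbb E\,\mathcal U_f(\psi_\delta/\beta)$. Its Lipschitz constant in the Cameron–Martin norm is at most $CL\|f\|_*$. Gaussian concentration gives $\log\mathbb Ee^{\tau F}\le C\tau^2L^2\|f\|_*^2$. By (3.10), $|W_\delta|\le C\delta^{\sigma/2-2}L^2$. Jensen's inequality and Proposition 3.2 therefore give
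$$\tau\langle F\rangle\le\log\langle e^{\tau F}\rangle^\delta+\log\langle e^{\mathcal R}\rangle-\langle\mathcal R\rangle\le CL^2\big(\tau^2\|f\|_*^2+\delta^{\sigma/2-2}\big).$$
Optimize over $\tau$ of either sign and use translation invariance. ∎

## 4. Convergence

In this section $\Lambda=\mathbb T$ and $m$ is fixed.

**Lemma 4.1.** *Fix $\delta$. Let $\varepsilon\to0$, with $L$ either fixed or tending to infinity. There is a local functional $\tilde v^0_x$, Euclidean covariant and independent of the choice of cutoff, such that*
$$\tilde v_{\delta,x_\varepsilon}(u^\varepsilon)\to\tilde v^0_x(u)$$
*whenever $x_\varepsilon\to x$, $u\in C^3$, and $\nabla^ju^\varepsilon\to\nabla^ju$ locally uniformly for $0\le j\le3$.*

*Proof.* For $\eta>0$, define $w^{n,\eta}$ by the recursion (3.6) with $1\{s\ge\eta\}$ inserted. These measures also satisfy Lemma 3.1. By bilinearity, the same induction gives
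$$|(w^n_{\ell,x}-w^{n,\eta}_{\ell,x})(T)|\le C\ell^{n\sigma-2}(\eta/\ell)^{\sigma/2}\|T\|_{n,\ell,x}.$$
Indeed, the integrand acquires a factor $(\eta/s)^{\sigma/2}$, which is at least one for $s<\eta$, and $(n-1)\sigma>\sigma/2$.

Now fix $\eta$. By dominated convergence in Fourier space, $\Gamma_s$ converges, uniformly for $s\in[\eta,\delta]$, to the radial kernel with symbol $\beta^2s^2\vartheta(s\sqrt{m^2+|p|^2})$. The numbers $z_s$ converge too. The exponent in $z_s/z$ is half of
$$\mathbb E_{m=1}\psi(0)^2-\mathbb E\psi(0)^2+G_{s,\infty}(0,0),$$
and the summands of this Fourier sum are $O((1+|p|)^{-4})$.

Thus $w^{n,\eta}_{\delta,x_\varepsilon}(T_{u^\varepsilon})$ is a finite-dimensional integral or Riemann sum over a bounded region, with a uniformly convergent continuous integrand. Its limit is Euclidean covariant and independent of the cutoff. Let $\eta\to0$, and note that $N_x$ also converges to a Euclidean covariant expression. ∎

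By (3.1), the Gaussian fields $\psi_\delta$ and $\psi_\delta-\psi_\ell$ converge in law in the topology required by this lemma. Their covariances converge, and all their derivatives have bounded variance.

By (2.1), the characteristic functionals of $\mu_{\varepsilon,L}$ are equicontinuous on $\mathcal S$. By the Minlos and Lévy theorems, weak convergence follows once $\langle\cos\phi(f)\rangle$ converges for each $f\in C_c^\infty$.

### Proof of Theorem 1

Let $z\ge0$ and fix $L$. By (3.4) and Proposition 3.2, $\langle\cos\phi(f)\rangle$ is within $O(\delta)$ of $\langle\cos(\psi_\delta(f)/\beta)\rangle^\delta$. The latter converges as $\varepsilon\to0$, by Lemma 4.1 and bounded convergence. Letting $\delta\to0$ proves convergence for $z\ge0$.

For the coupling $-z$, shift the field by $\pi/\beta$:
$$\langle F(\phi)\rangle_{-z}=\frac{\langle F(\phi+\pi/\beta)\,e^{-(m^2\pi/\beta)\int_{\mathbb T}\phi}\rangle_z}{\langle e^{-(m^2\pi/\beta)\int_{\mathbb T}\phi}\rangle_z}.$$
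The weight is uniformly integrable by (2.1), so these measures converge as well.

On the lattice, the weight is a decreasing function of $\phi$. For $f\ge0$, FKG gives $\langle e^{\phi(f)}\rangle_{-z}\le e^{\pi\|f\|_1/\beta}\langle e^{\phi(f)}\rangle_z$. Split a general $f$ into its positive and negative parts, use evenness and Cauchy–Schwarz, and let $\varepsilon\to0$. For either sign of the coupling,
$$\int e^{\phi(f)}d\mu_L\le\exp\big(\pi\|f\|_1/\beta+\mathbb E\phi(|f|)^2\big).$$
Hence the $j$-th Littlewood–Paley block of $\phi$, at any point, has $L^q(\mu_L)$ norm at most $C_q\sqrt{1+j}$, uniformly in $L$. For large $q$, the compact embeddings of weighted Besov spaces give the stated tightness. ∎

### Proof of Theorem 2, parts 1 and 2

Fix $f\in C_c^\infty$ and $\tau\in\mathbb R$. We first show that $P_{\varepsilon,L}(\tau)$ converges.

*Step 1: remove the small scales.* By (3.4) and (2.4), replacing $\mathcal U_f(\phi)$ by $\mathcal U_f(\psi_\delta/\beta)$ changes the pressure by $O(\delta)$. Proposition 3.2 and Lemma 2.3 then give
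$$P_{\varepsilon,L}(\tau)=L^{-2}\log\langle e^{\tau\mathcal U_f(\psi_\delta/\beta)}\rangle^\delta+O(\delta^{\sigma/2}),$$
uniformly in $\varepsilon\le\delta$ and $L$. So it suffices to prove, for each fixed $\delta$ and $\tau$ (including $\tau=0$), convergence of
$$L^{-2}\log\mathbb E\exp\int_{\mathbb T}a_x(\psi_\delta)\,dx,\qquad a_x(u)=\tilde v_{\delta,x}(u)+\tau\cos(u(f_x)/\beta).\tag{4.1}$$

*Step 2: remove the large scales.* By (3.10), $a_x$ is bounded, and it is Lipschitz in the $H^3$ norm on a fixed ball around $x$. Since $m>0$, (3.1) and (2.4) show that replacing $\psi_\delta$ by $\psi_\delta-\psi_\ell$ changes (4.1) by $o(1)$ as $\ell\to\infty$, uniformly in $\varepsilon$ and $L$. After this replacement, the variables $a_x$ have a finite range of dependence $A$.

*Step 3: localize.* Let $S$ be a square of side $\rho>A$, of any orientation. Pack $\mathbb T$ with translates of $S$ at mutual distance greater than $A$, using lattice translates for the lattice cutoff. This can be done leaving a fraction $O(A/\rho+\rho/L)$ uncovered. By independence and boundedness, the modified expression (4.1) equals
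$$\rho^{-2}\log\mathbb E\exp\int_Sa_x(\psi_\delta-\psi_\ell)\,dx+O(A/\rho+\rho/L).$$
The first term converges by Lemma 4.1. Now let $\rho\to\infty$, then $\ell\to\infty$, then $\delta\to0$.

This proves $P_{\varepsilon,L}\to P$ pointwise, with $P$ independent of the cutoff. Since $S$ had arbitrary orientation, $P$ is unchanged when $f$ is rotated or reflected.

*Step 4: differentiate.* The lattice bound (2.3) gives $P(\tau)+P(-\tau)=O(\tau^2)$. So the convex function $P$ is differentiable at $0$. For either cutoff, convexity yields
$$\langle\cos\phi(f)\rangle=P'_{\varepsilon,L}(0)\longrightarrow P'(0).$$

This proves part 1, and invariance under rotations and reflections. Translation invariance is inherited from the mollified measures. The lattice measures with $L/\varepsilon$ even are reflection positive by the Markov property, and this passes to the limit. The exponential bound follows from (2.1). ∎

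## 5. The mass gap

We work on the lattice, with $\varepsilon$ small and $L$ large. Constants may depend on $\beta,z,m$, but not on $\varepsilon$ or $L$ unless indicated.

### 5.1 Sign clusters

The density of $\phi$ is $\prod_{xy}e^{\phi(x)\phi(y)}$ times even single-site factors, where the product is over edges. Given $\phi$, open each edge with $\phi(x)\phi(y)>0$ independently with probability $1-e^{-2\phi(x)\phi(y)}$, and close all other edges [21]. Write $\mathbf P,\mathbf E$ for the joint law.

In the joint density, a closed edge has weight $e^{-|\phi(x)\phi(y)|}$, and an open edge forces equal signs. Hence, given $|\phi|$ and the open edges, the clusters have independent uniform signs.

Let $K$ be the cluster of the origin and $M=\int_K|\phi|$. Then
$$\langle\phi(0)\phi(x)\rangle=\mathbf E\big[|\phi(0)\phi(x)|\,1_{x\in K}\big].\tag{5.1}$$
For a deterministic set $A$ of measure $|A|$ and $h>0$, (2.1) gives
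$$e^{h^2|A|/(2m^2)}\ge\langle e^{h\int_A\phi}\rangle=\mathbf E\prod_{\text{clusters }K'}\cosh\Big(h\int_{K'\cap A}|\phi|\Big)\ge\tfrac12\mathbf E\big[e^{hM}1_{K\subset A}\big].$$
Optimizing in $h$,
$$\mathbf P(K\subset A,\ M\ge a)\le2e^{-m^2a^2/(2|A|)}.\tag{5.2}$$

By a fixed rule, choose a maximal $1$-separated subset of $K$ containing the origin. Let $n(K)$ be its cardinality.

**Lemma 5.1.** *There are $c_0,c>0$ such that, for all $n\ge2$,*
$$\mathbf P\big(n(K)=n,\ M\le c_0n\big)\le e^{-cn}.$$

*Proof.* Given $K$ and $\phi|_K$, let $\langle\cdot\rangle^K$ be the conditional law of $\phi1_{K^c}$. From the joint density, it is $\mu_{\varepsilon,L}$ conditioned on $\phi|_K=0$ and reweighted by factors $e^{-a_y|\phi(y)|}$ with $a_y\ge0$.

Take a smooth $u$, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. For a small $r<1/10$, to be fixed below, set
$$u_r=u(\cdot/r),\qquad f=(m^2-\Delta)u_r,\qquad\mathcal E(h)=\int(|\nabla h|^2+m^2h^2).$$
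For $\varepsilon\le r/10$ we have, with absolute constants,
$$\mathbb E\phi(f)^2=\mathcal E(u_r)\le C,\qquad\|f\|_1\le C,\qquad\|f\|_2\le C/r,\qquad\|f\|_*\le Cr .$$

A subscript $\tau\ge0$ will denote reweighting by $e^{\tau\mathcal U_f}$. Lemma 2.1 and the remark after it give
$$\langle\cos\phi(f_x)\rangle^K_\tau\ge\max\big\{\langle\cos\phi(f_x)\rangle_\tau,\ e^{-V_K(x)/2}\big\}.\tag{5.3}$$
Here $V_K(x)$ is the variance of $\phi(f_x)$ for the Gaussian field conditioned to vanish on $K$. By orthogonal projection for $\mathcal E$,
$$V_K(x)=\mathcal E(u_r)-\min\{\mathcal E(h):h=u_r(\cdot-x)\text{ on }K\}.$$

*The cluster lowers the variance.* Suppose $n(K)\ge2$ and $\operatorname{dist}(x,K)\le r$. Then $K$ leaves $B(x,5r)$. Inside that ball it contains two paths of diameter at least $r/2$, with $h=1$ on one and $h=0$ on the other.

Let $S$ be the square of side $10r$ centred at $x$. A path of this diameter on which $h=a$ meets at least $cr/\varepsilon$ rows of $S$, or that many columns. Their union $S'$ satisfies $|S'|\ge cr^2$. Summing along them gives
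$$\int_{S'}|h-a|^2\le Cr^2\int_S|\nabla h|^2 .$$
With the Poincaré inequality on $S$, this yields $|a-\bar h_S|^2\le C\mathcal E(h)$, where $\bar h_S$ is the mean of $h$ on $S$. Using both $a=0$ and $a=1$, we get $\mathcal E(h)\ge c$. So there is an absolute constant $c_*>0$ with
$$e^{-V_K(x)/2}\ge e^{-\mathcal E(u_r)/2}+3c_*.\tag{5.4}$$

*The interaction has a smaller effect.* Corollary 3.3 with $\delta=r^{1+\sigma/8}$ gives
$$\langle\cos\phi(f)\rangle\le e^{-\mathcal E(u_r)/2}+Cr^{\sigma/8}.$$
Fix $r$ so that the last term is at most $c_*$. By convexity and (2.3), $P'_{\varepsilon,L}(\tau)\le P'_{\varepsilon,L}(0)+C\tau$. Hence there is $\tau_0>0$ such that
$$\langle\cos\phi(f_x)\rangle_\tau\le e^{-\mathcal E(u_r)/2}+2c_*\qquad(0\le\tau\le\tau_0).\tag{5.5}$$

By (5.3), the difference $\langle\cos\phi(f_x)\rangle^K_\tau-\langle\cos\phi(f_x)\rangle_\tau$ is nonnegative for every $x$. If $n(K)\ge2$, then by (5.4) and (5.5) it is at least $c_*$ on a set of measure at least $r^2n(K)$. Integrating over $x$ and $\tau\in[0,\tau_0]$ gives
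$$\langle e^{\tau_0\mathcal U_f}\rangle^K\ge e^{\tau_0c_*r^2n(K)}\langle e^{\tau_0\mathcal U_f}\rangle .$$

On the other hand, $\mathcal U_f(\phi)\ge\mathcal U_f(\phi1_{K^c})-\|f\|_1M$. Therefore
$$\langle e^{\tau_0\mathcal U_f}\rangle\ge\mathbf E\big[e^{-\tau_0\|f\|_1M}\langle e^{\tau_0\mathcal U_f}\rangle^K\big].$$
Combining the last two displays,
$$\mathbf E\big[e^{\tau_0c_*r^2n(K)-\tau_0\|f\|_1M}\,1_{n(K)\ge2}\big]\le1 .$$
Markov's inequality finishes the proof. ∎

### 5.2 A covering lemma

A direct union bound in (5.2) fails by a constant factor in the exponent. There are $e^{Cn/\rho}$ tubes of length $n$ and width $\rho$, and (5.2) charges each only $e^{-cn/\rho}$. The next lemma lowers the entropy by letting the width depend on the curve.

**Lemma 5.2.** *There is an absolute constant $C_1$ with the following property. For each $\eta>0$ there is a finite set $\Sigma\subset[1,\infty)$ such that, for all large $n$, there are families $\mathcal F_\rho$, $\rho\in\Sigma$, satisfying:*

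* *$\log\#\mathcal F_\rho\le\eta n/\rho$;*
* *each member of $\mathcal F_\rho$ is a union of at most $C_1n/\rho$ discs of radius $\rho$;*
* *for every $1$-Lipschitz curve $\gamma:[0,n]\to\mathbb R^2$ with $\gamma(0)=0$, some member of some $\mathcal F_\rho$ contains the $1$-neighbourhood of $\gamma$.*

*Proof.* Let $D$ be a large integer and $n\ge D^{D^3}$. Extend $\gamma$ by a constant to $[0,n']$, where $n'\le2n$ is a multiple of $D^{D^3}$. Let $\gamma_j$ be its piecewise linear interpolation at the multiples of $D^j$.

The derivatives $\gamma_j'$ are averages of $\gamma'$ over nested partitions. Their increments are orthogonal, so
$$\sum_{j=1}^{D^3}\|\gamma'_{j-1}-\gamma'_j\|_2^2\le n'.$$
Choose $j$ whose term is at most $n'/D^3$, and put $\rho=D^{j-1}$.

Split $[0,n']$ into $n'/(D\rho)$ intervals of length $D\rho$. Call an interval bad if $|\gamma_{j-1}-\gamma_j|>\rho$ somewhere on it. By Cauchy–Schwarz, a bad interval contributes at least $\rho/D$ to $\|\gamma'_{j-1}-\gamma'_j\|_2^2$. So there are at most $n'/(D^2\rho)$ bad intervals. On a good interval, $\gamma$ stays within $2\rho$ of its chord.

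Record which intervals are bad, and record the values of $\gamma$ at all interval endpoints, rounded to $\rho\mathbb Z^2$. There are at most $(CD^2)^{n'/(D\rho)}$ records. From the record alone, we can cover the $1$-neighbourhood of each good piece by $CD$ discs of radius $\rho$, and that of each bad piece by $CD^2$ discs. This uses at most $C_1n/\rho$ discs in total.

Finally, choose $D$ with $2\log(CD^2)/D\le\eta$. ∎

### 5.3 Proof of Theorem 2, part 3

Suppose $n(K)=n$. The chosen $n$ points form a connected graph when we join those at distance at most $3$. Walking around a spanning tree and lifting to $\mathbb R^2$ gives a curve from the origin of length at most $6n$. The projection of its $1$-neighbourhood contains $K$. Also $K\subset B(0,3n)$.

Apply Lemma 5.2 with length $6n$. The projection of a member of $\mathcal F_\rho$ has lattice measure at most $C_2\rho n$, with $C_2$ absolute. Put $c_1=m^2c_0^2/(2C_2)$ and take $\eta=c_1/12$. By (5.2), for large $n$,
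$$\mathbf P\big(n(K)=n,\ M\ge c_0n\big)\le\sum_{\rho\in\Sigma}2e^{(6\eta-c_1)n/\rho}\le Ce^{-cn}.$$
Together with Lemma 5.1, this gives $m_*>0$, independent of $\varepsilon$ and $L$, such that
$$\mathbf P(x\in K)\le Ce^{-2m_*|x|}.$$
Here $|x|$ is the distance on the torus. By (5.1), Cauchy–Schwarz and (2.1),
$$0\le\langle\phi(0)\phi(x)\rangle\le C_\varepsilon e^{-m_*|x|},\tag{5.6}$$
uniformly in $L$.

It remains to pass to general observables, as in [22], and to remove the prefactor $C_\varepsilon$. At fixed $\varepsilon$, let $\mu_\varepsilon$ be a subsequential limit as $L\to\infty$ with $L/\varepsilon$ even. It is reflection positive and invariant under lattice translations. By part 1, $\mu_\varepsilon\to\mu$ as $\varepsilon\to0$.

Let $F$ be a real trigonometric polynomial in variables $\phi(f)$ with $f\in C_c^\infty(\{x_1>0\})$. Let $F^\theta$ be its reflection in $\{x_1=0\}$ and $F_t$ its translate by $(t,0)$. For $t\in\varepsilon\mathbb N$ set
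$$S(t)=\operatorname{Cov}_{\mu_\varepsilon}(F^\theta,F_t).$$
Lemma 2.2 and (5.6) give $|S(t)|\le C_{\varepsilon,F}e^{-m_*t}$. Reflection positivity gives $S(t)^2\le S(0)S(2t)$. Iterating,
$$|S(t)|\le S(0)^{1-2^{-j}}\big(C_{\varepsilon,F}e^{-m_*2^jt}\big)^{2^{-j}}\xrightarrow[j\to\infty]{}S(0)e^{-m_*t}.$$

Since $S(0)\le\operatorname{Var}_{\mu_\varepsilon}F$, letting $\varepsilon\to0$ yields
$$\operatorname{Cov}_\mu(F^\theta,F_t)\le e^{-m_*t}\operatorname{Var}_\mu F\qquad(t\ge0).$$
Cauchy–Schwarz for the reflection-positive form, applied to $F_{t/2}$ and $F'_{t/2}$, gives the bound for two observables. Density of trigonometric polynomials and Euclidean invariance complete the proof. ∎

## 6. Non-Gaussianity and the massless limit

Write $\hat\mu(f)=\int e^{i\phi(f)}d\mu$. A centred Gaussian measure satisfies $\hat\mu(nf)=\hat\mu(f)^{n^2}$. We contradict this identity by screening $n$ units of charge with $n$ particles.

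Let $\Theta(t)=\int_t^\infty s\vartheta(s)ds$. This is an even Schwartz function with $\Theta(0)=1$. For small $r$, choose $y$ with $|y|=r^{1-\sigma/16}$, and define $f\in\mathcal S$ by
$$\hat f(p)=\beta\,\Theta\big(r\sqrt{m^2+|p|^2}\big)(1-e^{-ip\cdot y}).$$
Note that $\int f=0$.

**Lemma 6.1.** *Let $z>0$. There are $c,C>0$ such that, for each $n\ge1$, some $c_n>0$ and all sufficiently small $r$,*
$$0\le\hat\mu(f)\le Cr^c,\qquad\hat\mu(nf)\ge c_nr^{2n\sigma},$$
*uniformly in $m\in(0,1]$.*

*Proof.* Use the mollifier cutoff. We have $\|f\|_2\le C/r$ and $\|f\|_*\le C|y|$. The momenta $1/|y|\le|p|\le c/r$ contribute at least $c\log(1/r)-C$ to the Gaussian variance of $\phi(f)$. Corollary 3.3 with $\delta=r^{1+\sigma/8}$ then gives the first bound.

For the second, let $Y=\psi_r(0)-\psi_r(y)$. Gaussian regression gives $Y=\phi(f^\varepsilon)+Y'$, where $Y'$ is independent of $\phi$ and $f^\varepsilon\to f$ in $\mathcal S$. Hence $\langle\cos n\phi(f^\varepsilon)\rangle\ge\langle\cos nY\rangle$, and it suffices to bound the latter from below, uniformly in $\varepsilon\le r$, $L$ and $m$.

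Let $B_1=B(0,r)$, $B_2=B(y,r)$ and $\Lambda=B_1\cup B_2$. Introduce independent uniform angles $\omega_1,\omega_2$, include them in $\mathbb E$, and set
$$V=z_\varepsilon\sum_{i=1}^2\int_{B_i}\cos(\psi+\omega_i),\qquad\mathcal O=\cos n(Y+\omega_1-\omega_2).$$
Then $\langle\cos nY\rangle\ge\langle\mathcal O\rangle_V$. To see this, first take the $\omega_i$ Gaussian. Conditioning them to vanish, and then restoring the interaction outside $\Lambda$, both increase the expectation by Lemma 2.1. Now let their variance tend to infinity. The same limit shows that (2.2) holds under $\langle\cdot\rangle_V$ for quadratic forms in $(\phi_\ell)$.

For small $r$, Proposition 3.2 applies with $\psi_\ell$ replaced by $\psi_\ell+\omega_i$ within distance $|y|/3$ of the centre of $B_i$. Indeed, its martingale identity holds for each fixed $\omega$, and the forms $N_x^*$ do not see the added constants. Take $\delta=r$ and $J=(2n+1)\sigma+1$, so that $k>2n+1$. Since $|W_r|\le Cr^{\sigma/2}$,
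$$\langle\mathcal O\rangle_V=(1+o(1))\,\mathbb E[\mathcal Oe^{W_r}]+O(r^J).\tag{6.1}$$

Let $W^j=\int w^j_{r,x}(T_{\psi_r+\omega})dx$, which is homogeneous of degree $j$ in $z$. Let $Z_j$ be the part of degree $j$ in $\exp\sum_{i\le k}W^i$. By Lemma 3.1 and (3.5), each $Z_j$ has bounded Gaussian $L^2$ norm.

Outside an event of Gaussian probability at most $Ce^{-cr^{-2\kappa}}$, we have $W_r=\sum_{j\le k}W^j$ and $|W^j|\le Cr^{j(\sigma-2\kappa)}$. Taylor's formula therefore gives
$$\mathbb E[\mathcal Oe^{W_r}]=\sum_{j\le2n}\mathbb E[\mathcal OZ_j]+O(r^{(2n+1/2)\sigma}).\tag{6.2}$$

By (3.9), modulo $z^{k+1}$, the series $\exp\sum W^i$ equals $\mathbb E[e^V\mid\psi_r,\omega]$ times a field-independent series with constant term one. Averaging over the angles gives $\mathbb E[\mathcal OV^j]=0$ for $j<2n$. So the sum in (6.2) equals
$$\frac{\mathbb E[\mathcal OV^{2n}]}{(2n)!}=\frac{(z_r/2)^{2n}}{(n!)^2}\int_{B_1^n\times B_2^n}\exp\Big(-\sum_{i<j}\big[G_{\varepsilon,r}(x_i,x_j)+G_{\varepsilon,r}(y_i,y_j)\big]-\tfrac12\mathbb E\Xi^2\Big)\prod_idx_i\,dy_i,$$
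where
$$\Xi=\sum_i(\psi_r(0)-\psi_r(x_i))-\sum_i(\psi_r(y)-\psi_r(y_i)).$$

By (3.1), $\mathbb E\Xi^2\le C_n$. By (3.2) and finite range, $|G_{\varepsilon,r}(x,x')|\le C\log(4r/|x-x'|)$ within each disc. Restricting to points at mutual distance at least $c_nr$ bounds the whole expression below by $c_n(z_rr^2)^{2n}$. By (3.3) this is at least $c_nr^{2n\sigma}$, which dominates the errors in (6.1) and (6.2). ∎

**Proof of Theorem 2, part 4.** The measure $\mu$ is even. If it were Gaussian, Lemma 6.1 would give $c_nr^{2n\sigma}\le(Cr^c)^{n^2}$. This is false for $n>2\sigma/c$ and small $r$. ∎

**Proof of Theorem 3.** Write $\mu^m$ for $\mu$ at mass $m$. On the lattice, increasing $m$ leaves $z_\varepsilon$ unchanged and reweights the measure by factors $e^{-c\phi(x)^2}$. By Lemma 2.1 and Theorem 2, $\hat\mu^m(h)$ is nondecreasing in $m$, so it converges as $m\downarrow0$.

On $\mathcal S_0=\{h\in\mathcal S:\int h=0\}$, part 2 of Theorem 2 gives
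$$|\hat\mu^m(h)-\hat\mu^m(h')|^2\le(h-h',(-\Delta)^{-1}(h-h')).$$
By the Minlos and Lévy theorems, the measures converge weakly on $\mathcal S_0'$, which is $\mathcal S'$ modulo constants. Euclidean invariance and reflection positivity pass to the limit.

The function $f$ of Lemma 6.1 converges in $\mathcal S_0$ as $m\to0$, and the bounds of that lemma are uniform in $m$. They therefore hold for the limit, which is consequently not Gaussian. ∎

## References

1. M. Gubinelli, M. Hairer, T. Oh, Y. Zine, *A simple construction of the sine-Gordon model via stochastic quantization*, arXiv preprint, December 2024.
2. J. Pelaič, *The subcritical finite-volume massive sine-Gordon model*, arXiv:2508.13778.
3. B. Bonnefont, H. Rajamäki, V. Vargas, *Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model*, arXiv:2610.32927.
4. F. Nicolò, J. Renn, A. Steinmann, *On the massive sine-Gordon equation in all regions of collapse*, Comm. Math. Phys. 105 (1986).
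5. J. Dimock, T. R. Hurd, *Sine-Gordon revisited*, Ann. Henri Poincaré 1 (2000).
6. S.-J. Meyer, *An FBSDE construction of the sine-Gordon EQFT for $\beta^2<\frac67 8\pi$ and perturbative renormalization in the full subcritical regime*, arXiv:2607.20632.
7. M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*, arXiv:2401.13648.
8. A. F. Radu, *Log-Sobolev inequality for the sine-Gordon model in the subcritical regime*, arXiv:2611.01403.
9. J. Fröhlich, Y. M. Park, *Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems*, Comm. Math. Phys. 59 (1978).
10. R. Bauerschmidt, C. Webb, *The Coleman correspondence at the free fermion point*, arXiv:2010.07096.
11. D. Bhattacharya, *The marginal sine-Gordon field theory*, arXiv:2611.29024.
12. J. Glimm, A. Jaffe, *Quantum Physics: A Functional Integral Point of View*, 2nd ed., Springer, 1987.
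13. H. Lacoin, R. Rhodes, V. Vargas, *A probabilistic approach of ultraviolet renormalization in the boundary Sine-Gordon model*, Probab. Theory Related Fields 185 (2023).
14. M. Aizenman, A. Burchard, *Hölder regularity and dimension bounds for random curves*, Duke Math. J. 99 (1999).
15. J. Ding, J. Xia, *Exponential decay of correlations in the two-dimensional random field Ising model*, arXiv:1905.05651.
16. M. Aizenman, M. Harel, R. Peled, *Exponential decay of correlations in the 2D random field Ising model*, arXiv:1907.06459.
17. J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).
18. C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, *Correlation inequalities on some partially ordered sets*, Comm. Math. Phys. 22 (1971).
19. C. M. Newman, *Normal fluctuations and the FKG inequalities*, Comm. Math. Phys. 74 (1980).
20. R. Bauerschmidt, *A simple method for finite range decomposition of quadratic forms and Gaussian fields*, Probab. Theory Related Fields 157 (2013).
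21. R. G. Edwards, A. D. Sokal, *Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm*, Phys. Rev. D 38 (1988).
22. B. Simon, *Correlation inequalities and the mass gap in $P(\phi)_2$. I*, Comm. Math. Phys. 31 (1973).
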